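\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\PROOF}{\noindent{\em Proof}\,: }
\newcommand{\QED}{\hfill$\diamond$\medskip}
\newcommand{\Step}[1]{\medskip\noindent{\bf #1}}

\title{Differential Rigidity without Hyperbolicity for\\ Affine Actions of Zariski Dense Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an affine action of a group $\Gamma$ on a compact homogeneous space. Suppose that the identity component of the Zariski closure of its linear part is semisimple, has no compact factors and fixes no nonzero vector. We show that every homeomorphism which conjugates a $C^\infty$ action of $\Gamma$ to this action is a $C^\infty$ diffeomorphism. The smooth action need not be close to the model, contain a hyperbolic element or preserve a volume, and $\Gamma$ may be free. The same holds for a class of non-algebraic models. For irreducible models, almost injective semiconjugacies are smooth away from finitely many fibers. As an application, every smooth action of $SL(n,\Z)$, $n\ge5$, on $\T^n$ which is standard on homology is, on a subgroup of finite index, the linear action with finitely many points blown up. The main tool is a frequency estimate for equivariant maps along a symmetric random walk.
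\end{abstract}

\section{Introduction}

Structural stability produces homeomorphisms, and for a single Anosov diffeomorphism these are hardly ever differentiable. Larger groups behave differently. Katok and Spatzier \cite{KS} proved that small perturbations of algebraic Anosov actions of higher rank lattices, and of most such actions of higher rank abelian groups, are smoothly conjugate to the original actions. At the core of their argument, hyperbolicity supplies a topological conjugacy, and an abelian group of higher rank forces it to be smooth along the invariant foliations.

This second step was later freed from the smallness of the perturbation. For abelian groups on nilmanifolds this was done by Fisher, Kalinin and Spatzier \cite{FKS} and by Rodriguez Hertz and Wang \cite{RHW}, and for lattices by Brown, Rodriguez Hertz and Wang \cite{BRHW}. See \cite{LM} for recent work on volume preserving Anosov actions of lattices on arbitrary manifolds. In another direction, Gorodnik, Hitchman and Spatzier \cite{GHS} dispensed with higher rank. They showed that for Zariski dense groups, a topological conjugacy between an affine action and a $C^1$-small perturbation of it is smooth. Theirs is the earlier result closest to ours.

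In all of these theorems the nonlinear action is uniformly hyperbolic or partially hyperbolic, either by assumption or because it is close to the model. Hyperbolicity is not a topological invariant, as Katok's slowing down of a toral automorphism shows \cite{K}. Without it much less is known. For actions of $\Z^{n-1}$ on $\T^n$ with Cartan homotopy data there is a measurable isomorphism with the linear model, which is smooth in the sense of Whitney on sets of large measure \cite{KK,KRH,KRH2}. Real analytic actions of higher rank lattices are treated in \cite{RHW2,RHW3}.

In this paper we show that for Zariski dense groups, differential rigidity requires neither closeness, nor hyperbolicity, nor higher rank. Say that a smooth action $\beta$ on $N$ {\em determines the smooth structure} if every homeomorphism $M\to N$ which conjugates a smooth action on a manifold $M$ to $\beta$ is a $C^\infty$ diffeomorphism. We prove this property for affine actions on compact homogeneous spaces (Theorem~\ref{affine}) as a case of a general criterion (Theorem~\ref{main}), which also applies to non-algebraic actions (Corollary~\ref{surfaces}). In Section 3 we allow the conjugacy to collapse sets, and show that it is still a diffeomorphism outside finitely many fibers. In Section 4 we deduce a global theorem for actions of $SL(n,\Z)$ on $\T^n$ with no dynamical hypothesis at all.

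The proof uses no invariant foliations. A conjugacy relates its own oscillation at a covector $\xi$, in the direction of a vector $e$ of the model, to its oscillation at $\gamma\xi$ in the direction $\gamma e$. Along a symmetric random walk $\gamma e$ grows exponentially. About $\gamma\xi$ we know nothing a priori. However, all stationary measures of the model are invariant, by a theorem of Benoist and Quint, and this property does pass through a homeomorphism. It prevents $\gamma\xi$ from decaying exponentially, which turns out to be enough.

Several ingredients have well known sources. Averaging the symbols of pseudodifferential operators over a random walk is the method by which DeWitt and Dolgopyat \cite{DD} obtain an essential spectral gap, and Lemma~\ref{gap} is essentially theirs. The bootstrap is related to radial estimates \cite{DZ}, and our linearization is an elementary form of Bony's \cite{Bony}. Lemma~\ref{drift} rests on an idea of Furstenberg and Kifer \cite{FK}. Wave front sets were used to prove smoothness of conjugacies in \cite{FKS}.

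Two limitations should be stated. Outside Section 4 the existence of a continuous conjugacy or semiconjugacy is a hypothesis, as it must be for free groups. Also, the method says nothing about abelian groups, for which a symmetric random walk does not expand.

All manifolds are closed, connected and $C^\infty$ unless they are open subsets of such manifolds, and smooth means $C^\infty$.

\section{Conjugacies of affine and other expanding actions}

\subsection{The main results}

Let $\mu$ be a symmetric probability measure on a group $\Gamma$, whose support is finite and generates $\Gamma$. Let $\mu^n$ denote its convolution powers. A probability measure $\nu$ on a compact $\Gamma$-space is {\em stationary} if $\sum\mu(\gamma)\gamma_*\nu=\nu$. Following Furstenberg, call the action {\em stiff} if every stationary measure is invariant. Stiffness is preserved by topological conjugacies.

For a smooth action on $N$ we write $\gamma e$ and $\gamma\xi$ for the induced actions on vectors and covectors. We say that $TN$ is {\em expanded on average} if for some $l\ge1$
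\[
\inf_{e\in TN,\ |e|=1}\ \sum_\gamma\mu^l(\gamma)\log|\gamma e|>0 .
\]
The infimum becomes arbitrarily large for multiples of $l$, so the condition does not depend on the Riemannian metric. We use the same term for $T^*N$.

\begin{Theorem}\label{main}
Let $\alpha$ and $\beta$ be smooth actions of $\Gamma$ on $M$ and $N$, and let $h:M\to N$ be a continuous equivariant map. Assume that $\alpha$ is stiff and that $TN$ is expanded on average. Then $h$ is $C^\infty$.

If in addition $h$ is a homeomorphism, $\beta$ preserves a smooth volume and $T^*N$ is expanded on average, then $h$ is a $C^\infty$ diffeomorphism.
\end{Theorem}

When $h$ is a homeomorphism, $\alpha$ is stiff precisely when $\beta$ is. Thus all hypotheses concern the model $\beta$.

Let $H$ be a connected Lie group with Lie algebra $\mathfrak h$, let $\Lambda\subset H$ be a cocompact lattice, and put $X=H/\Lambda$. An {\em affine map} of $X$ has the form $x\Lambda\mapsto gA(x)\Lambda$, where $g\in H$ and $A$ is an automorphism of $H$ with $A(\Lambda)=\Lambda$. It preserves Haar measure. In the framing of $X$ by right invariant vector fields its derivative is a constant element of $GL(\mathfrak h)$, its {\em linear part}.

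\begin{Theorem}\label{affine}
Let $\beta$ be an action of an arbitrary group $\Gamma$ on $X$ by affine maps. Suppose that the identity component of the Zariski closure of the linear part is semisimple, has no compact factors, and fixes no nonzero vector of $\mathfrak h$. Then every homeomorphism which conjugates a smooth action of $\Gamma$ to $\beta$ is a $C^\infty$ diffeomorphism.
\end{Theorem}

This applies to every Zariski dense subgroup of $SL(d,\Z)$, $d\ge2$, acting on $\T^d$. It also applies to every Zariski dense subgroup of a noncompact simple Lie group $G$ acting on a compact quotient $G/\Lambda$, although no element is Anosov there. Such an action is therefore not smooth for any other differentiable structure on $X$, exotic or not. If it is structurally stable, then it is locally $C^\infty$-rigid. Some condition on fixed vectors is needed, as a product with a trivial action shows.

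\begin{Corollary}\label{surfaces}
Let $\beta$ be a smooth area preserving action of $\Gamma$ on a surface $N$, and suppose that $TN$ is expanded on average. Then $\beta$ determines the smooth structure.
\end{Corollary}

Expansion on average is an open condition in the $C^1$ topology. Hence the corollary covers, for instance, all small area preserving perturbations of a nonabelian free subgroup of $SL(2,\Z)$ of finite rank acting on $\T^2$.

\subsection{Proof of Theorem \ref{main}}

We first prove a deterministic criterion for the regularity of an equivariant map, in a local form which will be needed again in Section 3. Then we collect the facts about random walks which allow us to verify it. Finally we show that a smooth conjugacy has no critical points.

Fix a Riemannian metric on $M$ and put $d=\dim M$. Embed $N$ in some $\R^q$ and use the induced metric. We write $\gamma x$ for $\alpha(\gamma)x$, and $\Jac(\gamma,x)=|\det D_x\alpha(\gamma)|$.

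\subsubsection{Preliminaries on semiclassical operators}

By a {\em symbol} we mean a smooth function $a(x,\xi)$ on $T^*M$, with values in $\R$ or in real matrices, which is even in $\xi$ and independent of $\xi$ for large $|\xi|$. Thus $a=a_\infty(x)+b$, where $b$ has compact support. Fix a partition of unity $\{\phi_i\}$ subordinate to a finite atlas, and cutoff functions $\phi_i'$ in the same charts, equal to $1$ near $\supp\phi_i$. For $0<\hbar\le1$ put
\[
\Op_\hbar(a)=a_\infty+\sum_i\phi_i'\,b(x,\hbar D)\,\phi_i ,
\]
using the standard left quantization in each chart. These operators preserve real functions. We will use the following standard facts \cite[Chapters 4, 9 and 14]{Zw}.

\begin{enumerate}
\item[(P1)] The kernel of $\Op_\hbar(b)$ satisfies $|\nabla_x^jK(x,y)|\le C_{j,k}\hbar^{-d-j}(1+d(x,y)/\hbar)^{-k}$ for all $j,k$. Hence $\Op_\hbar(a)$ is uniformly bounded on $L^2$. For scalar $a$, its commutator with a $\theta$-H\"older function has norm $O(\hbar^\theta)$ on $L^2$, by Schur's test. If $w$ vanishes on a fixed neighborhood of the projection of $\supp a$ to $M$, then $\Op_\hbar(a)w=O(\hbar^\infty)\|w\|_\infty$.

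\item[(P2)] Up to errors of norm $O(\hbar)$ on $L^2$, we have $\Op_\hbar(a)\Op_\hbar(a')=\Op_\hbar(aa')$ and $\Op_\hbar(a)^*=\Op_\hbar(a^T)$. If $f$ is a diffeomorphism and $\hat f$ the induced map of $T^*M$, then
$(\Op_\hbar(a)w)\circ f=\Op_\hbar(a\circ\hat f)(w\circ f)+O(\hbar\|w\|_2)$ in $L^2$.

\item[(P3)] If $a$ vanishes near the zero section, then $\|\Op_\hbar(a)w\|_\infty\le C_k\hbar^k\|w\|_{C^k}$ for all $k$.
\end{enumerate}

Fix a symbol $\psi(\xi)$ with values in $[0,1]$, equal to $0$ for $|\xi|\le1$ and to $1$ for $|\xi|\ge2$. The operator $A_\hbar=\Op_\hbar(\psi)$ retains the frequencies above $1/\hbar$. If $h:M\to\R^q$ is $\theta$-H\"older, write
\[
h=h_\rho+v_\rho,\qquad v_\rho=A_\rho h .
\]
By (P1) and (P3),
\begin{equation}\label{approx}
\|h_\rho\|_{C^k}=O(\rho^{-k}),\qquad \|v_\rho\|_\infty=O(\rho^\theta).
\end{equation}

\subsubsection{A regularity criterion}

\begin{Proposition}\label{criterion}
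Let $h:M\to N$ be H\"older and equivariant, let $\Omega\subset M$ be open and invariant, and let $s>0$. Suppose that there is a compact set $C_0\subset\Omega$ with the following property. For every compact $C\subset\Omega$ there are a finitely supported probability measure $m$ on $\Gamma$ and a number $R>1$ such that
\begin{equation}\label{E}
\sum_{\gamma:\ \gamma x\in C_0,\ |\gamma\xi|\ge2}m(\gamma)\,\Jac(\gamma,x)\,|\gamma e|^2\ \ge\ 64R^{2s}
\end{equation}
for all $x\in C$, all $\xi\in T_x^*M$ with $|\xi|\ge R$, and all unit vectors $e\in T_{h(x)}N$. Then $h$ belongs to the Sobolev space $H^t_{\rm loc}(\Omega)$ for every $t<s$.
\end{Proposition}

\PROOF Let $\theta\le1/2$ be a H\"older exponent of $h$. Consider the statement
\[
(H_t)\qquad \|A_\hbar h\|_{L^2(C)}=O(\hbar^t)\quad\mbox{for every compact }C\subset\Omega .
\]
It holds for $t=0$. We will show that $(H_t)$ implies $(H_{t'})$ whenever $t<t'\le\min(s,t+\theta/2)$. This gives $(H_s)$. The functions $h_{2^{-j-1}}-h_{2^{-j}}$ are then $O(2^{-js})$ in $L^2_{\rm loc}(\Omega)$ and $O(2^{jk})$ in $H^k$ for every $k$. By interpolation their sum converges in $H^t_{\rm loc}(\Omega)$ for all $t<s$, as required.

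Assume $(H_t)$. Let $\chi:M\to[0,1]$ be any smooth function with compact support $C\subset\Omega$ and equal to $1$ on $C_0$. Take $m$ and $R$ for this $C$, and put
\[
K=64R^{2s},\qquad Q(\hbar)=\|\chi A_\hbar h\|_2 .
\]
We have to prove that $Q(\hbar)=O(\hbar^{t'})$.

Define $\eta\in(0,1)$ by $(1-\eta)(t+\theta)=t'$, and put $\rho=\hbar^{1-\eta}$. Choose $\chi_1\in C_c^\infty(\Omega)$ equal to $1$ on an open set $U$ which contains $C$ and all $\gamma^{-1}C$, $\gamma\in\supp m$. Set $v=v_\rho$ and $u=\chi_1v$. Then
\begin{equation}\label{sizes}
\|u\|_2=O(\rho^t),\qquad \rho^\theta\|u\|_2=O(\hbar^{t'}),\qquad \hbar\|u\|_2^2=O(\hbar^{2t'}).
\end{equation}
Below, error terms are measured in $L^2$, and $\Op$ means $\Op_\hbar$. Call a scalar symbol {\em admissible} if it vanishes near the zero section and its support projects into $U$. Since $h-u=h_\rho+(1-\chi_1)v$ and $\hbar/\rho=\hbar^\eta$, we see from (P1), (P3) and (\ref{approx}) that
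\begin{equation}\label{hu}
\Op(a)h=\Op(a)u+O(\hbar^\infty)\qquad\mbox{for admissible }a.
\end{equation}

\Step{Step 1: Linearization of the equivariance relation.}
Let $\pi$ be the nearest point retraction onto $N$. For $y\in N$ its derivative is the orthogonal projection $\Pi(y)$ onto $T_yN$. Let $B_\gamma:\R^q\to\R^q$ be a smooth compactly supported map which agrees with $\beta(\gamma)\circ\pi$ near $N$. Put $f=\alpha(\gamma)$. Since $h\circ f=B_\gamma(h)$, Taylor's formula gives
\[
v\circ f=DB_\gamma(h)\,v+\bigl(B_\gamma(h_\rho)-h_\rho\circ f\bigr)+w,\qquad |w|\le{\rm const}\,|v|^2 .
\]
Apply $\Op(a)$ for an admissible $a$. The middle term has $C^k$ norm $O(\rho^{-k})$, so it contributes $O(\hbar^\infty)$ by (P3). By (P1) we may multiply the other two terms by $\chi_1$. We have $\|\chi_1w\|_2=O(\rho^\theta\|u\|_2)$. As $DB_\gamma(h)$ is $\theta$-H\"older, commuting it with $\Op(a)$ costs $O(\hbar^\theta\|u\|_2)$. Hence, by (\ref{sizes}),
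\begin{equation}\label{lin}
\Op(a)(v\circ f)=DB_\gamma(h)\Op(a)u+O(\hbar^{t'}).
\end{equation}

For $\gamma\in\supp m$ define the admissible symbol $a_\gamma(x,\xi)=\chi(\gamma x)\psi(\gamma\xi)$, and put $U_\gamma=\Op(a_\gamma)u$. By (\ref{hu}), (P2) and (P1),
\[
(\chi A_\hbar h)\circ f=\Op(a_\gamma)(u\circ f)+O(\hbar^{t'})=\Op(a_\gamma)(v\circ f)+O(\hbar^{t'}).
\]
Now use (\ref{lin}) with $a=a_\gamma$, once for $\gamma$ and once for the identity element. We obtain
\begin{equation}\label{two}
(\chi A_\hbar h)\circ f=DB_\gamma(h)U_\gamma+O(\hbar^{t'}),\qquad (1-\Pi(h))U_\gamma=O(\hbar^{t'}).
\end{equation}

\Step{Step 2: Averaging over the group.}
Let $L=K/\min_{\supp m}m$, and consider the continuous positive definite matrix functions
\[
G_\gamma(x)=\Jac(\gamma,x)\,DB_\gamma(h(x))^TDB_\gamma(h(x))+L\,\bigl(1-\Pi(h(x))\bigr).
\]
Changing variables by $f$ in the integral which defines $Q(\hbar)^2$, and using (\ref{two}), we get
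\[
\langle G_\gamma U_\gamma,U_\gamma\rangle\le2Q(\hbar)^2+O(\hbar^{2t'}).
\]
Choose smooth symmetric matrix functions $\tilde G_\gamma$ with $G_\gamma/2\le\tilde G_\gamma\le G_\gamma$, and define the symbol
\[
p=\sum_\gamma m(\gamma)\,a_\gamma^2\,\tilde G_\gamma .
\]
Averaging the last inequality and applying (P2) and (\ref{sizes}), we find that
\begin{equation}\label{upper}
\langle\Op(p)u,u\rangle\le2Q(\hbar)^2+O(\hbar^{2t'}).
\end{equation}

Let $x\in C$ and $|\xi|\ge R$. The matrix $\sum m(\gamma)a_\gamma^2G_\gamma$ preserves $T_{h(x)}N$ and its orthogonal complement. On the former it is at least $K$ by (\ref{E}). On the latter it is at least $K$ by the choice of $L$, because $a_\gamma(x,\xi)=1$ for at least one $\gamma\in\supp m$. Thus $p\ge K/2$ on the support of the admissible symbol $a'=\chi(x)\psi(\xi/R)$. It follows that
\[
p-\frac K{16}a'^2=\frac{a'^2}4\Bigl(p-\frac K4\Bigr)+\sum_\gamma m(\gamma)\Bigl(1-\frac{a'^2}4\Bigr)a_\gamma^2\,\tilde G_\gamma
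\]
is a finite sum of squares of symmetric matrix symbols. So (P2) gives
\begin{equation}\label{lower}
\langle\Op(p)u,u\rangle\ge\frac K{16}\|\Op(a')u\|_2^2-O(\hbar\|u\|_2^2).
\end{equation}

\Step{Step 3: Iteration over scales.}
Since $\Op_\hbar(a')=\chi A_{\hbar/R}$, we conclude from (\ref{hu}), (\ref{upper}) and (\ref{lower}) that
\[
Q(\hbar/R)^2\le\frac{32}K\,Q(\hbar)^2+O(\hbar^{2t'}).
\]
Put $S(\hbar)=\hbar^{-2t'}Q(\hbar)^2$. As $K\ge64R^{2t'}$, we have $S(\hbar/R)\le S(\hbar)/2+O(1)$. The function $S$ is bounded on $[1/R,1]$, and hence on $(0,1]$. This proves $(H_{t'})$. \QED

The H\"older hypothesis is automatic in our situation.

\begin{Lemma}\label{holder}
If $TN$ is expanded on average, then every continuous equivariant map $h:M\to N$ is H\"older.
\end{Lemma}

\PROOF There is a finite set $F\subset\Gamma$ such that every tangent vector of $N$ is stretched at least threefold by some element of $F$. So for some $d_0>0$, the distance between any two points at distance at most $d_0$ is at least doubled by some element of $F$. Choose $d_1>0$ such that $d(x,x')<d_1$ implies $d(hx,hx')\le d_0$. Let $L\ge2$ be a Lipschitz constant for all elements of $\alpha(F)$. If $0<d(hx,hx')=r\le d_0$, then a word in $F$ of length $k\le1+\log_2(d_0/r)$ moves $hx$ and $hx'$ more than $d_0$ apart. Therefore $L^kd(x,x')\ge d_1$, and $d(x,x')\ge{\rm const}\cdot r^{\log_2L}$. \QED

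\subsubsection{Drift of random walks}

Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$. Let $Z$ be a compact metric $\Gamma$-space and $\sigma:\supp\mu\times Z\to\R$ a continuous function. For $z_0\in Z$ put $z_k=\gamma_kz_{k-1}$ and $S_n=\sum_{k=1}^n\sigma(\gamma_k,z_{k-1})$. The {\em drift} of $\sigma$ for a stationary measure $\nu$ is $\sum\mu(\gamma)\int\sigma(\gamma,z)\,d\nu$. The following lemma is standard.

\begin{Lemma}\label{lln}
Suppose that the drift is at least $c$ for every ergodic stationary measure. Then for each $\varepsilon>0$ the probability that $S_n\ge(c-\varepsilon)n$ tends to $1$, uniformly in $z_0$.
\end{Lemma}

\PROOF Average the laws of $z_0,\dots,z_{l-1}$, allowing $z_0$ to depend on $l$. Every limit of these averages is stationary. Hence for some $l$ the expectation of $S_l$ is at least $(c-\varepsilon/2)l$ for all $z_0$. Cut $S_n$ into blocks of length $l$, and subtract from each block its conditional expectation given the past. The resulting variables are bounded and orthogonal, so Chebyshev's inequality applies. \QED

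If $TN$ is expanded on average, then $\log(|\gamma e|/|e|)$ has drift bounded below by a positive constant for all stationary measures on the projectivized tangent bundle. So there is $\lambda>0$ such that
\begin{equation}\label{growth}
\mu^n\{\gamma:|\gamma e|\ge e^{\lambda n}|e|\}\to1\quad\mbox{uniformly in }e\in TN.
\end{equation}
Moreover, for $l$ as in the definition and all small $\delta>0$, Taylor's formula gives
\begin{equation}\label{moment}
\sup_{|e|=1}\sum_\gamma\mu^l(\gamma)|\gamma e|^{-\delta}<1 .
\end{equation}
The same statements hold for $T^*N$ if it is expanded on average.

On the projectivized cotangent bundle $PT^*M$ we consider the two functions
\[
\sigma_1(\gamma,[\xi])=\log\frac{|\gamma\xi|}{|\xi|},\qquad \sigma_2(\gamma,[\xi])=\log\Jac(\gamma,x)\qquad(\xi\in T_x^*M).
\]
The next lemma replaces hyperbolicity of $\alpha$.

\begin{Lemma}\label{drift}
Let $\hat\nu$ be an ergodic stationary measure on $PT^*M$ whose projection $\nu$ to $M$ is invariant. Then $\sigma_1$ has nonnegative drift and $\sigma_2$ has zero drift.
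\end{Lemma}

\PROOF Let $c(\gamma,x)$ be a real cocycle over $(M,\nu)$ which is bounded for each $\gamma$. Since $\nu$ is invariant, $\gamma\mapsto\int c(\gamma,x)\,d\nu$ is a homomorphism. Since $\mu$ is symmetric, this homomorphism has mean zero for every $\mu^n$. This applies to $\log\Jac$, and proves the second claim.

Let $\hat\nu_x$ be the conditional measures of $\hat\nu$, and let $V_x\subset T_x^*M$ be the span of the support of $\hat\nu_x$. As $\nu$ is invariant, stationarity means that $\hat\nu_x=\sum\mu(\gamma)\gamma_*\hat\nu_{\gamma^{-1}x}$. Hence $\gamma V_{\gamma^{-1}x}\subset V_x$ almost everywhere, for $\gamma\in\supp\mu$. By symmetry equality holds. Thus $c(\gamma,x)=\log|\det(\gamma|V_x)|$ is a cocycle of the kind just considered.

Let $\ell$ be the drift of $\sigma_1$. By Birkhoff's theorem, $\frac1n\log|\gamma_n\cdots\gamma_1\xi|\to\ell$ almost surely, for $\hat\nu$-almost every $[\xi]$. For almost every $x$, the space $V_x$ has a basis of such covectors. By Hadamard's inequality, almost surely
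\[
\limsup_{n\to\infty}\frac1n\,c(\gamma_n\cdots\gamma_1,x)\le\ell\,\dim V_x .
\]
The variables $\frac1nc(\gamma_n\cdots\gamma_1,x)$ are uniformly bounded and have mean zero. So $\ell\ge0$ by Fatou's lemma. \QED

To exclude critical points we need a spectral gap for the model.

\begin{Lemma}\label{gap}
Suppose that $\beta$ preserves a smooth volume and that $T^*N$ is expanded on average. Then there is $l\ge1$ such that the powers of the operator $T\varphi=\sum\mu^l(\gamma)\,\varphi\circ\beta(\gamma)$ on $L^2(N)$ converge, exponentially fast in norm, to the conditional expectation with respect to a finite partition of $N$.
\end{Lemma}

\PROOF Use a metric on $N$ whose volume is the invariant one. Choose an even $l$ and $\delta=2s>0$ such that (\ref{moment}) holds for covectors. The operator $T$ is self-adjoint on $L^2$, with $0\le T\le1$, and it is bounded on every Sobolev space.

By convexity, $\|T\varphi\|_{H^{-s}}^2\le\sum\mu^l(\gamma)\|\varphi\circ\beta(\gamma)\|_{H^{-s}}^2$. The right side is the quadratic form of a pseudodifferential operator with principal symbol $\sum\mu^l(\gamma)|\gamma\xi|^{-2s}$. So G\aa rding's inequality gives
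\[
\|T\varphi\|_{H^{-s}}\le\kappa_0\|\varphi\|_{H^{-s}}+{\rm const}\,\|\varphi\|_{H^{-s-1/2}}\qquad\mbox{for some }\kappa_0<1 .
\]
Such an inequality, with a compact embedding into the weaker space, bounds the essential spectral radius of $T$ on $H^{-s}$ by $\kappa_0$ \cite{He}. Hence there are $\kappa<1$ and a nonzero real polynomial $P$ such that $P(T)T^k$ has norm $O(\kappa^k)$ on $H^{-s}$. Also, the fixed space of $T$ has finite dimension.

For smooth $\varphi$ we get $\langle P(T)^2T^k\varphi,\varphi\rangle=O(\kappa^k)$. So the spectral measure of $\varphi$ is carried by $[0,\kappa]$ and the roots of $P$. Smooth functions are dense, so $1$ is isolated in the spectrum of $T$ on $L^2$. By strict convexity, the fixed space consists of the functions invariant under all elements of $\supp\mu^l$. As it has finite dimension, it is the space of functions measurable with respect to a finite partition. \QED

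\subsubsection{Smoothness and invertibility of the conjugacy}

\Step{Step 1: Smoothness.}
Since $\alpha$ is stiff, Lemma~\ref{drift} applies to every ergodic stationary measure on $PT^*M$. Fix $s>0$, and choose $\varepsilon>0$ with $(2s+1)\varepsilon<2\lambda$. By Lemma~\ref{lln} and (\ref{growth}), for large $n$ and all $x,\xi,e$, each of the events
\begin{equation}\label{events}
|\gamma\xi|\ge e^{-\varepsilon n}|\xi|,\qquad \Jac(\gamma,x)\ge e^{-\varepsilon n},\qquad |\gamma e|\ge e^{\lambda n}|e|
\end{equation}
has $\mu^n$-probability at least $0.9$. Take $\Omega=C_0=M$, $m=\mu^n$ and $R=2e^{\varepsilon n}$. The left side of (\ref{E}) is at least $\frac12e^{(2\lambda-\varepsilon)n}$, which exceeds $64R^{2s}$ for large $n$. By Lemma~\ref{holder} and Proposition~\ref{criterion}, $h\in H^t$ for all $t<s$. As $s$ is arbitrary, $h$ is $C^\infty$.

\Step{Step 2: Absence of critical points.}
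Now make the additional assumptions of the theorem. Then $\dim N=d$. Let $\vol_N$ be the invariant volume, and let $J\ge0$ be the Jacobian of $h$ with respect to $\vol_M$ and $\vol_N$. It is a Lipschitz function, and
\begin{equation}\label{J}
J(x)=\Jac(\gamma,x)\,J(\gamma x).
\end{equation}
Since $h$ is bijective, it maps $J\vol_M$ to $\vol_N$. In particular, $j=J\circ h^{-1}$ is positive almost everywhere on $N$.

Choose $\delta_0>0$ so that $W=\{j>\delta_0\}$ fills at least nine tenths of each atom of the partition in Lemma~\ref{gap}. Then for some $\kappa<1$ the set $E_k=\{T^k1_W<1/2\}$ has volume $O(\kappa^k)$. Choose $\varepsilon>0$ with $\kappa e^{(d+2)\varepsilon l}<1$. Let $k$ be large and $y=h(x)\notin E_k$. By (\ref{events}) with $n=kl$, there is $\gamma$ with $\gamma y\in W$ and $\Jac(\gamma,x)\ge e^{-\varepsilon kl}$. So $j(y)\ge\delta_0e^{-\varepsilon kl}$ by (\ref{J}). We have shown that
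\[
\vol_N\{j<\delta_0e^{-\varepsilon kl}\}=O(\kappa^k).
\]
By the choice of $\varepsilon$,
\begin{equation}\label{int}
\int_{\{J>0\}}J^{-d-1}\,d\vol_M=\int_Nj^{-d-2}\,d\vol_N<\infty .
\end{equation}

Suppose that $J$ vanishes somewhere. As $M$ is connected, $J$ takes every small positive value $r$. As $J$ is Lipschitz, it lies between $r/2$ and $2r$ on a ball of radius comparable to $r$. This ball contributes at least ${\rm const}\cdot r^{-1}$ to the first integral in (\ref{int}). Letting $r\to0$ gives a contradiction. Thus $J>0$, and $h$ is a diffeomorphism.

This completes the proof of Theorem~\ref{main}. \QED

\subsection{Proof of the consequences of Theorem \ref{main}}

\subsubsection{Proof of Theorem \ref{affine}}

We will use two known results.

\medskip\noindent{\bf Theorem (Benoist--Quint \cite[Theorem 1.1]{BQ2}).} {\em Let $\Lambda'$ be a lattice in a real Lie group $G'$, and let $\mu'$ be a compactly supported probability measure on $G'$. Suppose that the Zariski closure of the group generated by ${\rm Ad}(\supp\mu')$ is Zariski connected and semisimple, without compact factors. Then every ergodic stationary measure on $G'/\Lambda'$ is invariant under $\supp\mu'$.}

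\medskip\noindent{\bf Theorem (Furstenberg \cite{Fu}; see also \cite{FK}).} {\em Let $\mu'$ be a finitely supported probability measure on $SL(V)$ whose support generates an unbounded group. Suppose that this group is strongly irreducible, i.e.\ preserves no finite union of proper nonzero subspaces. Then $\frac1n\int\log|ge|\,d\mu'^n(g)$ converges to a positive constant, uniformly in unit vectors $e\in V$.}
\medskip

The conclusion of Theorem~\ref{affine} concerns only the homeomorphism, so we may replace $\Gamma$ by a subgroup. After passing to finite index, the Zariski closure $S$ of the linear part is connected. A Zariski dense subgroup of $S$ contains a finitely generated one \cite{Tits}. So we may assume that $\Gamma$ is finitely generated, and choose $\mu$ as in Section 2.1.

Write each generator as $x\Lambda\mapsto gA(x)\Lambda$. Let $D$ be the group generated by the automorphisms $A$, with the discrete topology. Then $\Lambda'=\Lambda\rtimes D$ is a cocompact lattice in the Lie group $G'=H\rtimes D$, and $X=G'/\Lambda'$. The generators act as left translations by elements of $G'$, whose adjoint actions are the linear parts. So $\beta$ is stiff by the theorem of Benoist and Quint.

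Both $\mathfrak h$ and $\mathfrak h^*$ are direct sums of nontrivial irreducible representations of $S$. On each summand $\Gamma$ acts with determinant one. It acts strongly irreducibly, because $S$ is connected. Its image is unbounded, because compact linear groups are algebraic and $S$ has no compact factors. Applying Furstenberg's theorem to the largest component of a vector, we see that $TX$ and $T^*X$ are expanded on average. Theorem~\ref{main} now applies. \QED

\subsubsection{Proof of Corollary \ref{surfaces}}

The area form identifies vectors with covectors, equivariantly up to sign. So $T^*N$ is expanded on average. Building on the work of Brown and Rodriguez Hertz \cite{BRH}, Chung \cite{Ch} proved that under the hypotheses of the corollary every ergodic stationary measure is finitely supported or is the normalized area. A finitely supported stationary measure is invariant, by the maximum principle. Hence $\beta$ is stiff, and Theorem~\ref{main} applies. \QED

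\section{Semiconjugacies of affine actions}

We now allow $h$ to collapse sets. The action upstairs need no longer be stiff, as the blow-ups of Katok and Lewis \cite{KL} show. We will see that the resulting singularities are confined to finitely many fibers.

\begin{Theorem}\label{semi}
Let $\Gamma$ be finitely generated, and let $\beta$ be one of the following actions on a space $X$:
\begin{enumerate}
\item[(a)] the linear action on $\T^n$, $n\ge2$, of a subgroup of $SL(n,\Z)$ which is strongly irreducible on $\R^n$;
\item[(b)] the action by translations on $G/\Lambda$ of a Zariski dense subgroup of $G$, where $G$ is a connected noncompact simple Lie group with finite center and $\Lambda$ is a cocompact lattice.
\end{enumerate}
Let $\alpha$ be a smooth action of $\Gamma$ on $M$. Let $h:M\to X$ be a continuous equivariant map such that Haar almost every point has exactly one preimage. Then there is a finite invariant set $Y\subset X$ such that $h$ is a $C^\infty$ diffeomorphism from $M\setminus h^{-1}(Y)$ onto $X\setminus Y$.
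\end{Theorem}

\PROOF Choose $\mu$ as before. By Furstenberg's theorem $TX$ is expanded on average. So $h$ is H\"older, and (\ref{growth}) and (\ref{moment}) hold. Haar measure is ergodic. Benoist and Quint \cite{BQ1} proved the following in both cases; see also \cite{BFLM}.

\begin{enumerate}
\item[(B1)] Every ergodic stationary measure on $X$ is Haar measure or the uniform measure on a finite orbit.
\item[(B2)] The uniform measures on any sequence of distinct finite orbits converge to Haar measure.
\item[(B3)] Every proper closed invariant subset of $X$ is finite.
\end{enumerate}

For a finite invariant set $Y$, write $\Omega_Y=M\setminus h^{-1}(Y)$. For $\varepsilon>0$, call $Y$ {\em $\varepsilon$-good} if $\sigma_1$ and $\sigma_2$ have drift at least $-\varepsilon$ for every ergodic stationary measure on $PT^*M$ which is carried by the part over $\Omega_Y$.

\Step{Step 1: Good sets exist.}
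Exactly one probability measure on $M$ projects to Haar measure. By uniqueness it is invariant. Let $\hat\nu$ be a stationary measure on $PT^*M$ which projects to Haar measure. Its ergodic components do so as well, since Haar measure is ergodic. By Lemma~\ref{drift}, both drifts of $\hat\nu$ are nonnegative.

Suppose that there is no $\varepsilon$-good set. By (B1), there are ergodic stationary measures $\hat\nu_k$, lying over distinct finite orbits, for which one of the two drifts is less than $-\varepsilon$. By (B2), any limit of the $\hat\nu_k$ is a stationary measure over Haar measure. Drift is continuous in the measure, so this limit has a negative drift. This is a contradiction.

\Step{Step 2: Regularity off a good set.}
Let $s>0$ and $3(2s+1)\varepsilon<2\lambda$, and let $Y$ be $\varepsilon$-good. We claim that $h\in H^t_{\rm loc}(\Omega_Y)$ for all $t<s$. We may assume that $Y$ is nonempty, since otherwise the argument in Step 1 of Section 2.2.4 applies directly.

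We use a function of the kind introduced by Eskin and Margulis \cite{EM}. Put $F(y)=d(y,Y)^{-\delta}$, with $\delta$ as in (\ref{moment}), and let $P$ be the Markov operator of $\mu$ on $X$. Linearizing at the points of $Y$ and using (\ref{moment}), we get $P^lF\le a_0F+b_0$ with $a_0<1$. Also $PF\le{\rm const}\,F$. Hence there are $a<1$ and $b>0$ such that
\begin{equation}\label{rec}
P^nF\le b\,a^nF+b\qquad(n\ge0).
\end{equation}
Set $C_0=h^{-1}\{F\le20b\}$, and let $C\subset\Omega_Y$ be compact. By (\ref{rec}) and Markov's inequality, for all large $n$ and all $x\in C$ we have $\gamma x\in C_0$ with $\mu^n$-probability at least $0.9$.

Let $D$ be an upper bound for $|\sigma_1|$ and $|\sigma_2|$ on $\supp\mu\times PT^*M$. Choose $r>0$ with $Dr^\delta b\le\varepsilon/100$. Let $\phi:X\to[0,1]$ be continuous, equal to $1$ on $Y$, and supported in the $r$-neighborhood of $Y$. Then $\phi\le r^\delta F$. The functions $\sigma_i+D\,\phi\circ h$ have drift at least $-\varepsilon$ for {\em every} ergodic stationary measure on $PT^*M$. Indeed, over $\Omega_Y$ this follows from the goodness of $Y$, and over $Y$ these functions are nonnegative.

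Let $S_n^{(i)}$ be the sums of $\sigma_i$ along a random trajectory, and let $y_k$ be the projection of the trajectory to $X$. By Lemma~\ref{lln}, for large $n$
\[
S_n^{(i)}+D\sum_{k<n}\phi(y_k)\ge-2\varepsilon n
\]
with probability at least $0.95$, for any starting point. If the trajectory starts over $C$ and $n$ is large, then by (\ref{rec}) the expectation of $D\sum_{k<n}\phi(y_k)$ is at most $\varepsilon n/50$. So this sum exceeds $\varepsilon n$ with probability at most $0.02$.

Thus for $x\in C$ and large $n$, each of the three events (\ref{events}), with $3\varepsilon$ in place of $\varepsilon$, has probability at least $0.9$. So does the event $\gamma x\in C_0$. Take $m=\mu^n$ and $R=2e^{3\varepsilon n}$. The left side of (\ref{E}) is at least $\frac12e^{(2\lambda-3\varepsilon)n}$, which exceeds $64R^{2s}$ for large $n$. The claim follows from Proposition~\ref{criterion}.

\Step{Step 3: Injectivity off a finite set.}
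By Steps 1 and 2 and the Sobolev embedding theorem, there is a finite invariant set $Y$ such that $h$ is of class $C^{d+1}$ on $\Omega_Y$. The map $h:\Omega_Y\to X\setminus Y$ is proper. So its critical values form a closed invariant subset of $X\setminus Y$, which has measure zero by Sard's theorem. By (B3), its union with $Y$ is finite. Replace $Y$ by this union.

Now $h:\Omega_Y\to X\setminus Y$ is a proper submersion, and almost all of its fibers are single points. Hence $\dim M=\dim X$, and this map is a covering with one sheet. So it is a $C^{d+1}$ diffeomorphism.

\Step{Step 4: Smoothness off the same set.}
Since $h$ is injective on $\Omega_Y$, it follows from (B1) that every stationary measure carried by $\Omega_Y$ is invariant. By Lemma~\ref{drift}, the set $Y$ is $\varepsilon$-good for every $\varepsilon>0$. Step 2 now shows that $h$ is $C^\infty$ on $\Omega_Y$. \QED

\section{Lattice actions on tori}

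For lattices of higher rank the semiconjugacy exists for topological reasons, and we obtain a global result.

\begin{Theorem}\label{lattice}
Let $\Gamma\subset SL(n,\Z)$, $n\ge3$, be a subgroup of finite index. Let $\alpha$ be a smooth action of $\Gamma$ on $\T^n$ such that each $\alpha(\gamma)$ is homotopic to the automorphism $\gamma$. Assume that a subgroup of finite index lifts to an action on $\R^n$. Then there are a subgroup $\Gamma_1$ of finite index, a finite $\Gamma_1$-invariant set $Y\subset\T^n$, and a continuous map $h:\T^n\to\T^n$ homotopic to the identity, such that
\[
h\circ\alpha(\gamma)=\gamma\circ h\qquad(\gamma\in\Gamma_1),
\]
and $h$ is a $C^\infty$ diffeomorphism from $\T^n\setminus h^{-1}(Y)$ onto $\T^n\setminus Y$. If $h$ is injective, then it is a $C^\infty$ diffeomorphism of $\T^n$.
\end{Theorem}

The lifting assumption holds automatically if $\Gamma=SL(n,\Z)$ with $n\ge5$, and also if $\alpha$ preserves some probability measure \cite[Remark 1.5]{BRHW}.

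\medskip
\PROOF Brown, Rodriguez Hertz and Wang \cite[Theorem 1.3]{BRHW} proved that a continuous action of a lattice of this kind on a nilmanifold, which lifts to the universal cover and whose linear data contain a hyperbolic element, is semiconjugate to its linear data on a subgroup of finite index. The semiconjugacy is continuous and homotopic to the identity. This gives $\Gamma_1$ and $h$.

The units of a totally real number field of degree $n$ provide a subgroup $\Delta\cong\Z^{n-1}$ of $\Gamma_1$, all of whose nontrivial elements are hyperbolic. The restriction of $\alpha$ to $\Delta$ is then an action with Cartan homotopy data, and $h$ is a semiconjugacy, homotopic to the identity, from this restriction to its linear model. For such actions with $n\ge3$, Katok and Rodriguez Hertz \cite{KRH}, building on \cite{KK}, proved that Lebesgue almost every point has exactly one preimage under the semiconjugacy.

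The group $\Gamma_1$ is finitely generated and Zariski dense in $SL(n,\R)$. So Theorem~\ref{semi}(a) gives the set $Y$. The last assertion follows from Theorem~\ref{affine}. \QED

\noindent{\em Remark.} The set $Y$ cannot be omitted. This is shown by a known variant of the blow-up of Katok and Lewis \cite{KL}; compare \cite{St}. Let $\varphi_t$ be the flow on $[0,\infty)$ of a smooth vector field which equals $r\,\partial_r$ near $0$ and for $r\ge2$, vanishes at $r=1$, and is positive for $r>1$. For unit vectors $\omega\in\R^n$ put
\[
g\cdot(r\omega)=\varphi_{\log|g\omega|}(r)\,\frac{g\omega}{|g\omega|}.
\]
This is a smooth action of $SL(n,\R)$ on $\R^n$. A radial diffeomorphism conjugates its restriction to $\{r>1\}$ to the linear action on $\R^n\setminus\{0\}$. So the closed unit ball can be glued into $\T^n$ in place of the origin. The result is a smooth action of $SL(n,\Z)$ on $\T^n$, standard on homology, for which $h$ collapses this ball to a point.

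\end{document}
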